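\documentclass[12pt]{amsart}
\usepackage[margin=2.0cm]{geometry}
\usepackage{amssymb}

\newcommand{\R}{{\mathbb R}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\PP}{{\mathbb P}}
\DeclareMathOperator{\dv}{div}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\title[Minimal volume of the Meissner bodies]{The Meissner bodies have minimal volume among convex bodies of constant width in $\R^3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
By the theorem of Blaschke and Lebesgue, the Reuleaux triangle has the least area among planar bodies of given constant width. Bonnesen and Fenchel conjectured in 1934 that the two Meissner bodies play the same role in three-dimensional Euclidean space. We prove this conjecture, and show that there are no other minimizers.
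\end{abstract}

\maketitle

\section{Introduction}

We work in $\R^3$, with origin $o$, scalar product $\langle\cdot,\cdot\rangle$ and norm $|\cdot|$. The closed ball with center $z$ and radius $r$ is $B(z,r)$, volume is $V$, and surface area is $S$. For $t\in\R$, we put $t^+=\max\{t,0\}$ and $t^-=(-t)^+$. A convex body has \emph{constant width} $D$ if its orthogonal projection to every line has length $D$.

In the plane, Blaschke \cite{Bla15} and Lebesgue \cite{Leb14} showed that the Reuleaux triangle is the body of constant width $D$ of least area. B\"or\"oczky, Sagmeister \cite{BoS22} gave a proof, with a stability estimate, that works on all surfaces of constant curvature. The subject of this paper is the same question in $\R^3$.

A Reuleaux tetrahedron is the intersection of the four balls of radius $D$ centered at the vertices of a regular tetrahedron of edge length $D$. For an edge $e$ of a tetrahedron, the planes of the two faces through $e$ cut the space into four wedges. Let $W_e$ be the one vertically opposite to the wedge containing the tetrahedron. The \emph{spindle} of $e$ is the intersection of all balls of radius $D$ containing $e$. To round the edge $e$ means to replace the part of the Reuleaux tetrahedron in $W_e$ by the part of the spindle in $W_e$. Rounding one edge from each pair of opposite edges produces a body of constant width $D$, called a \emph{Meissner body} (see Meissner, Schilling \cite{MeS12}). There are two of them up to congruence, and both have volume $V_MD^3$, where
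$$
V_M=\pi\left(\frac23-\frac{\sqrt3}4\arccos\frac13\right)=0.419860\ldots
$$
Our main result is the conjecture of Bonnesen, Fenchel \cite{BoF34}.

\begin{theorem}\label{main}
If $K\subset\R^3$ is a convex body of constant width $D$, then
$$
V(K)\geq V_MD^3,
$$
and equality holds exactly when $K$ is a Meissner body.
\end{theorem}

Blaschke's relation \eqref{Blaschke} below turns this into a statement about surface area.

\begin{corollary}
If $K\subset\R^3$ is a convex body of constant width $D$, then $S(K)\geq\pi\bigl(2-\frac{\sqrt3}2\arccos\frac13\bigr)D^2$, and equality holds exactly when $K$ is a Meissner body.
\end{corollary}

For $D=1$, the lower bound $0.3649$ of Chakerian \cite{Cha66} was improved in 2026 to $0.3807$ by Nishioka \cite{Nis26}, to $0.4110$ by Hyra (as reported in \cite{Jia26}), and to $0.41275$ by Jiang \cite{Jia26}. Campi, Colesanti, Gronchi \cite{CCG96} solved the problem for bodies of revolution, and Anciaux, Guilfoyle \cite{AnG11} found a necessary condition for minimizers. Hynd \cite{Hyn23} and Bogosel \cite{Bog26} reduced the conjecture to a sequence of finite-dimensional problems. For surveys, see Kawohl, Weber \cite{KaW11} and Martini, Montejano, Oliveros \cite{MMO19}. For high dimensions, see Schramm \cite{Sch88} and Arman, Bondarenko, Nazarov, Prymak, Radchenko \cite{ABNPR}.

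The proof runs as follows. In Section~\ref{seccone}, we attach to $K$ a convex cone in $\R^4$ that is contained in its dual. In Section~\ref{secsmall}, the spherical area of the dual cone shows that a body with $V(K)\leq V_M$ has almost maximal circumradius. Such a body touches its circumsphere at the vertices of an almost regular tetrahedron. In Section~\ref{sectetra}, we cut $K$ along the face planes of this tetrahedron, and split $19V(K)-S(K)$ accordingly. The parts above the faces are estimated in Section~\ref{secfaces}, and the parts along the edges in Section~\ref{secedges}. Both estimates are equalities for the Meissner bodies.

Several ingredients come from earlier work. The idea of bounding the surface area by the flux of a vector field, and then using Blaschke's relation, is due to Hyra (see \cite{Jia26}). The radial field $Y$ in Section~\ref{secedges} is Hyra's. Jiang \cite{Jia26} used the contact tetrahedron, the deficits of its squared edge lengths, its spindles and the Schl\"afli formula to obtain a non-sharp bound. Contact points also drive the planar argument in \cite{BoS22}.

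No computer search is involved. The numerical inequalities below concern explicit elementary functions, and the decimals in them are rounded in the safe direction.

\section{The cone of a body of constant width}
\label{seccone}

From now on, $K\subset\R^3$ has constant width $1$. We use the following classical facts (see \cite{MMO19}). The body $K$ is strictly convex, and $K=\bigcap_{y\in K}B(y,1)$. If $u$ is an exterior unit normal at $x\in\partial K$, then the \emph{opposite point} $y=x-u$ lies in $K$. Finally, Blaschke's relation states that
\begin{equation}\label{Blaschke}
S(K)=2V(K)+\frac{2\pi}3.
\end{equation}

In particular, $K$ contains the spindle of each of its chords. For a chord of length $d=2\sin\alpha$, a sector of angle $\varphi$ of the spindle has volume $\varphi V_d$, and its curved boundary has area $\varphi S_d$, where
$$
V_d=\sin\alpha-\alpha\cos\alpha-\tfrac13\sin^3\alpha,\qquad S_d=2(\sin\alpha-\alpha\cos\alpha).
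$$

Suppose that $K\subset B(o,R)$ with $R^2<\frac12$. Then $B(o,1-R)\subset K$. We set
$$
k=1-2R^2,\qquad\beta=1-R^2,\qquad\psi(y)=R^2-|y|^2,\qquad
\Phi(y)=\left(\sqrt2\,y,\frac{\beta-|y|^2}{\sqrt k}\right)\in\R^4.
$$
For $y,y'\in K$, direct calculation gives
\begin{equation}\label{kernel}
\langle\Phi(y),\Phi(y')\rangle=1-|y-y'|^2+\frac{\psi(y)\psi(y')}k\geq\frac{\psi(y)\psi(y')}k\geq0.
\end{equation}
Hence the convex cone $\mathcal C$ generated by $\Phi(K)$ is contained in its dual cone.

\section{Bodies of small circumradius}
\label{secsmall}

In this section, we fix $R^2=0.3706$. Thus $k=0.2588$ and $\beta=0.6294$, and we put $r_0=\frac k{2R}=0.212560\ldots$ The notation introduced below is used only in this section.

\begin{prop}\label{small}
If $K\subset B(o,R)$, then $V(K)>0.41987>V_M$.
\end{prop}

For $b\in B(o,R)$, we write
$$
r=|b|,\qquad s=r^2,\qquad\tau=\sqrt{\beta+s},\qquad\theta=1-\tau,\qquad\sigma=\sqrt{k/2+s}.
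$$
For a convex body $C\subset B(o,R)$, let $L(C)=\bigcup_{b\in C}B(b,\theta)$. This set is convex, since $\theta$ is concave in $b$. For $r_0\leq p\leq r$, let $\tau_p$ and $\sigma_p$ be the values of $\tau$ and $\sigma$ at $s=p^2$, and let
$$
m=\tau_p-p,\qquad a=\sqrt{s-p^2},\qquad\gamma=\arctan\frac ap-\arctan\frac a{\tau_p}=a\int_p^{\tau_p}\frac{dv}{a^2+v^2}.
$$
We consider three functions of $(s,p)$:
$$
\mathcal V=\frac23\Bigl(1-\frac{\tau_p}\tau\Bigr)-\frac{a^2m}3+\theta^2a\gamma+\frac23\theta^3\Bigl(\frac{\tau_p}\tau-\frac pr\Bigr),\qquad
\mathcal S=1-\frac{\sigma_p}\sigma,\qquad\mathcal O=1-\frac pr.
$$
Given a polytope $C$ with $B(o,r_0)\subset C\subset B(o,R)$, we set
$$
[f]=\int_{\partial C}\partial_sf(|b|^2,p)\,dS(b),
$$
where $p$ is the distance from $o$ to the plane of the facet containing $b$.

A plane at distance $p$ meets $B(o,r)$ in a disk. Its solid angle at $o$ is $2\pi\mathcal O$, so $[\mathcal O]=2\pi$. If we send $b$ to the unit vector in the direction of $(\sqrt2\,b,\sqrt k)$, then the image of the disk in $S^3$ has area $2\pi\mathcal S$. Hence $2[\mathcal S]$ is the area of the image of $\partial C$.

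\begin{lemma}\label{swept}
For such a polytope, $V(L(C))\geq[\mathcal V]$.
\end{lemma}

\begin{proof}
Consider the points $b+\theta u$ of two types. In the first, $b\in{\rm int}\,C\setminus\{o\}$ and $u=b/r$. In the second, $b$ is in the relative interior of a facet with exterior unit normal $n$, and $u$ is on the open arc between the unit vectors $b/r$ and $(b+mn)/\tau$.

In both cases, $u-b/\tau$ is an exterior normal to $C\cap B(o,r)$ at $b$. Thus $b$ maximizes $\langle\cdot,u\rangle+\theta$ on this set, and $b+\theta u$ is a smooth boundary point of $L_r=L(C\cap B(o,r))$ with normal $u$. Moving $b$ away from $o$, within the facet for the second type, shows that this point is interior to $L_{r'}$ for $r'>r$. Therefore the point determines $r$, then $u$, and then $b$.

It follows that the volume of the union of these points and $L_0$ is an integral over $\partial C$, with a density depending only on $|b|$ and $p$. To identify the density, let $C$ be $B(o,r)$ cut by a single plane at distance $p$. Then the union fills $L(C)$ up to a null set, and the integral over the disk is the volume of the part of $L(C)$ in the cone over the disk.

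This part is computed from three pieces. The sector of $B(-mn,1)$ spanned by the disk has volume $\frac{2\pi}3(1-\tau_p/\tau)$. Moving its apex to $o$ removes $\frac\pi3a^2m$. The circular sector of radius $\theta$ and angle $\gamma$, rotated along the rim of the disk, adds $\pi\theta^2a\gamma+\frac{2\pi}3\theta^3(\tau_p/\tau-p/r)$. The total is $\pi\mathcal V$, so the density is $\partial_s\mathcal V$.
\end{proof}

We choose $\lambda$ and $\mu$ so that, for $p=r_0$, the function $\mathcal V-\lambda\mathcal S-\mu\mathcal O$ and its $s$-derivative vanish at $s=0.145$. At this point, $\tau=0.88$, and to seven decimals
$$
\begin{array}{lll}
\mathcal V=0.0274056,&\mathcal S=0.2023592,&\mathcal O=0.4417901,\\
\partial_s\mathcal V=0.1847165,&\partial_s\mathcal S=1.4534272,&\partial_s\mathcal O=1.9248618.
\end{array}
$$
This gives $\lambda=0.114229\ldots$, $\mu=0.009711\ldots$ and
\begin{equation}\label{lambdamu}
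\lambda+2\mu>0.13365.
\end{equation}
We have $\mathcal V-\lambda\mathcal S-\mu\mathcal O=a^2c(s,p)$, where
$$
c(s,p)=-\frac m3+\frac{2(1-\theta^3)}{3\tau(\tau+\tau_p)}+\theta^2\frac\gamma a-\frac\lambda{\sigma(\sigma+\sigma_p)}-\frac{\mu-\frac23\theta^3}{r(r+p)}.
$$

\begin{lemma}\label{cpositive}
We have $c(s,r_0)\geq0$ for $r_0^2\leq s\leq R^2$.
\end{lemma}

\begin{proof}
The function $c(s)=c(s,r_0)$ is holomorphic on $\mathbb C\setminus(-\infty,0]$. It tends to zero at infinity, and has integrable singularities on the cut. Cauchy's formula yields
$$
c(s)=\frac1\pi\int_0^\infty\frac{N(u)}{\sqrt u\,(u+r_0^2)}\,\frac{du}{u+s},
$$
where $N(u)/\sqrt u$ is the imaginary part of $a^2c$ at $s=-u+i0$. We claim that $N$ changes sign at most four times.

For $u<\beta$, writing $\theta=1-\sqrt{\beta-u}$, we have
$$
N(u)=\frac\pi2\theta^2\sqrt{u(u+r_0^2)}+\Bigl(\frac23\theta^3-\mu\Bigr)r_0-\lambda\sigma_{r_0}\sqrt{\frac u{u-k/2}},
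$$
where the last term is absent if $u<k/2$. So $N$ increases on $(0,k/2)$ and on $(k/2,\beta)$.

For $u=\beta+t^2$ with $t>0$, we have
$$
N=2r_0t(\sqrt u-t)+\Bigl(\frac23-\mu\Bigr)r_0-\lambda\sigma_{r_0}\sqrt{\frac u{u-k/2}}-2t\sqrt u\,I,\qquad
I=\int_{r_0}^{\tau_{r_0}}\frac{v^2\,dv}{t^2+\tau_{r_0}^2-v^2}.
$$
If $t\leq0.16$, then $I>1.13$ and $(tI)'\geq I-\tau_{r_0}>0.3$. The derivative of the first three terms of $N$ is less than $0.35$, so $N$ decreases. If $t\geq0.16$, then Jensen's inequality for the weight $v^2$ gives $I\geq0.181/(t^2+0.264)$, and hence
$$
N\leq0.092+\min\{0.338t,\,0.134\}-0.362\,\frac{t\sqrt{\beta+t^2}}{t^2+0.264}<0.
$$
Thus the signs of $N$ form a subsequence of $-,+,-,+,-$, as claimed.

By the variation diminishing property of the kernel $1/(u+s)$ (see Karlin \cite{Kar68}), $c$ has at most four positive zeros, counted with multiplicity. Now $c(s)\to-\infty$ as $s\to0$, while $c(r_0^2)>0.007$ and $c(R^2)>0.00008$. So there is a zero in $(0,r_0^2)$. If $c$ were negative somewhere in $(r_0^2,R^2)$, then this interval, which contains the multiple zero $0.145$, would contain at least four more. This is impossible.
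\end{proof}

\begin{lemma}\label{cmonotone}
We have $\partial_s(a^2\partial_pc)\geq0$ and $\partial_pc\geq0$ for $r_0\leq p\leq r\leq R$.
\end{lemma}

\begin{proof}
The second inequality follows by integrating the first from $s=p^2$. With $q(x,y)=\frac{x-y}{x(x+y)}$, we have
$$
a^2\partial_pc=\frac{a^2m}{3\tau_p}-\frac{2(1-\theta^3)p}{3\tau_p}\,q(\tau,\tau_p)-\theta^2\Bigl(\frac m{\tau_p}-\frac{p\gamma}a\Bigr)+\frac{\lambda p}{\sigma_p}\,q(\sigma,\sigma_p)+\Bigl(\mu-\frac23\theta^3\Bigr)q(r,p).
$$
In each occurrence, $\partial_sq=\frac1{2x^3}\bigl(1-\frac{2x^2}{(x+y)^2}\bigr)\leq\frac1{4y^3}$. The bracket in the third term is non-negative, and its derivative is $p\int_p^{\tau_p}(a^2+v^2)^{-2}dv\leq\frac1{3s}$. Therefore the derivatives of the five terms are at least
$$
\frac m{3\tau_p},\qquad-\frac p{6\tau_p^4}-0.001,\qquad-\frac{\theta^2}{3s},\qquad0,\qquad-0.005,
$$
and the fourth is at least $0.09$ if $s\leq0.12$.

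As $\frac m{3\tau_p}-\frac p{6\tau_p^4}$ decreases in $p$, we may replace $p$ by $r$ in it. The resulting function
$$
\frac{\tau-r}{3\tau}-\frac r{6\tau^4}-\frac{(1-\tau)^2}{3r^2}
$$
of $r\in[r_0,R]$ exceeds $-0.07$, and it exceeds $0.02$ if $r^2\geq0.12$. The lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{small}]
First let $C$ be a polytope as above. The derivative $\partial_s\bigl(a^2(c(s,p)-c(s,r_0))\bigr)$ is the integral of $\partial_pc+a^2\partial_s\partial_pc$, taken at $(s,p')$, over $r_0\leq p'\leq p$. This is non-negative by Lemma~\ref{cmonotone}, because $0\leq a^2\leq s-p'^2$.

On a facet with normal $n$, the function $2\partial_s(a^2c(s,r_0))$ is the divergence of $c(s,r_0)(b-pn)$. Hence $2[a^2c(s,r_0)]$ is the integral of $c(s,r_0)\langle b,\nu_1+\nu_2\rangle$ over the edges of $C$, where $\nu_1,\nu_2$ are the exterior conormals of the two facets. Here $\nu_1+\nu_2$ is an exterior normal to $C$, so the integral is non-negative by Lemma~\ref{cpositive}. Together with Lemma~\ref{swept}, we obtain
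\begin{equation}\label{LC}
V(L(C))\geq\lambda[\mathcal S]+2\pi\mu.
\end{equation}

Now let $C=\{b\colon|y|^2-2\langle y,b\rangle\leq\beta\mbox{ for all }y\in K\}$. Since $B(o,1-R)\subset K\subset B(o,R)$, we have $B(o,r_0)\subset C\subset B(o,R)$. If $b\in C$, then $K\subset B(b,\tau)$, so $B(b,\theta)\subset K$. Thus $L(C)\subset K$.

The vectors $(\sqrt2\,b,\sqrt k)$ with $b\in C$ generate the dual cone of $\mathcal C$. The surface areas of a convex body in $S^3$ and of its dual add up to $4\pi$, and surface area is monotone under inclusion (see Schneider, Weil \cite[Section~6.5]{ScW08}). So by \eqref{kernel}, the image of $\partial C$ in $S^3$ has area at least $2\pi$. Approximating $C$ by polytopes, we deduce from \eqref{LC} and \eqref{lambdamu} that $V(K)\geq\pi(\lambda+2\mu)>0.41987$.
\end{proof}

\section{The contact tetrahedron}
\label{sectetra}

In Sections~\ref{sectetra}--\ref{secedges}, the ball $B(o,R)$ is the circumscribed ball of $K$, and $R^2>0.3706$. Thus $k<0.2588$.

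There are at most four points $p_j\in K\cap\partial B(o,R)$ and weights $\kappa_j>0$ with $\sum\kappa_jp_j=o$ and $\sum\kappa_j=4$ (see \cite[Lemma~3.1]{BoS22}). We set
$$
\psi_j(y)=1-|y-p_j|^2=\langle\Phi(y),\Phi(p_j)\rangle,\qquad\delta_{ij}=1-|p_i-p_j|^2\quad(i\neq j),
$$
and write $s_i=\sum_{j\neq i}\delta_{ij}$ and $\Sigma=\sum_{i<j}\delta_{ij}$. Then
\begin{equation}\label{sumpsi}
\sum_j\kappa_j\psi_j=4(k+\psi),\qquad\mbox{and so}\qquad\kappa_i+\sum_{j\neq i}\delta_{ij}\kappa_j=4k.
\end{equation}
In particular, $\kappa_i\leq4k<\frac43$, and there are exactly four points. Summing over $i$ gives $\sum_{i<j}(\kappa_i+\kappa_j)\delta_{ij}=16k-4$, where $4-8k\leq\kappa_i+\kappa_j\leq8k$. We conclude that
\begin{equation}\label{basic}
\Sigma<0.073,\qquad0\leq4k-1=8\bigl(\tfrac38-R^2\bigr)\leq2k\Sigma,\qquad4k(1-s_j)\leq\kappa_j\leq4k.
\end{equation}

Let $P=[p_1,p_2,p_3,p_4]$, and define $v$ by $V(P)=\frac{\sqrt2}{12}v$. Let $\Delta=(\delta_{ij})$, with zero diagonal, so that $\|\Delta\|\leq\Sigma$. The Gram matrix of the vectors $\Phi(p_j)=(\sqrt2\,p_j,\sqrt k)$ is $H={\rm Id}+\Delta$. Hence $0<4kv^2=\det H\leq1$.

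For an edge $e$ of $P$, let $d_e$ be its length, $\delta_e=1-d_e^2$, and $\varphi_e$ its dihedral angle. Let $e'$ be the opposite edge, and $\bar\delta_e=\Sigma-\delta_e-\delta_{e'}$. We put $Q=\sum\delta_e^2$. We write $A$ and $O$ for the sums of $\delta_e\delta_f$ over the twelve adjacent pairs and the three opposite pairs of edges, respectively. Then
$$
\Sigma^2=Q+2A+2O,\qquad A\leq2Q,\qquad A\leq\Sigma^2/3.
$$

\medskip
The face planes of $P$ cut $K$ into $P$, four parts above the faces, and the six sets $K\cap W_e$. Indeed, the remaining four regions meet $B(o,R)$ only in the vertices.

Consider a ray from $p_i$ through the opposite face. It leaves $K$ at a distance $r\leq1$, making an angle $\omega_0$ with the normal there. We set $f=\frac{19}3r^3-r^2/\cos\omega_0$, and integrate with respect to the solid angle at $p_i$ to define
$$
\mathcal F=\sum_{i=1}^4\int\Bigl(\frac{16}3-f\Bigr)d\Omega\geq0.
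$$
With $\chi(d)=19V_d-S_d$, we further define
\begin{align*}
G_e&=19V(K\cap W_e)-S(W_e\cap\partial K)-\varphi_e\chi(d_e),\\
\mathcal M&=\frac{16}3\Bigl(2\sum_e\varphi_e-4\pi\Bigr)-57V(P)+\sum_e\varphi_e\chi(d_e).
\end{align*}
The solid angles of $P$ add up to $2\sum\varphi_e-4\pi$, and each of the four cones of rays covers $P$. Therefore $19V(K)-S(K)=\mathcal M-\mathcal F+\sum G_e$.

Let $\mathcal M_0$ be the value of $\mathcal M$ when $\Sigma=0$, and let $G_0$ be the value of $G_e$ for an edge of a Meissner body that is not rounded. For a Meissner body, the last identity and \eqref{Blaschke} give
$$
3G_0=17V_M-\frac{2\pi}3-\mathcal M_0=0.0022995\ldots
$$
In general, they give
\begin{equation}\label{split}
17\bigl(V(K)-V_M\bigr)=(\mathcal M-\mathcal M_0)-\mathcal F+\sum_eG_e-3G_0.
\end{equation}

\begin{lemma}\label{mainterm}
Let $\varphi_0=\arccos\frac13$ and $\ell_e=\delta_e+3\delta_{e'}-\bar\delta_e$. Then
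\begin{gather}
\label{angles}
-0.38\Sigma^2\leq\varphi_e-\varphi_0+\tfrac{\sqrt2}6\ell_e\leq0.49\Sigma^2,\\
\label{M}
\mathcal M-\mathcal M_0\geq1.559\Sigma+1.18Q-0.55A-4.02O.
\end{gather}
\end{lemma}

\begin{proof}
The Cayley--Menger formula reads
$$
2v^2=2-\Sigma-Q+A+\sum_{\{e,e'\}}\delta_e\delta_{e'}(2\delta_e+2\delta_{e'}-\Sigma)+\sum_{i<j<l}\delta_{ij}\delta_{jl}\delta_{il}.
$$
The first sum is at most $\Sigma O$ in absolute value, and the second is at most $\Sigma A/9$. Squaring now verifies that
\begin{equation}\label{v}
-0.29\Sigma^2\leq v-1+\tfrac14\Sigma\leq-\tfrac9{32}Q+0.195A-0.04O\leq0.02\Sigma^2.
\end{equation}
For $e=[p_1,p_2]$, we have $2\sqrt2\cot\varphi_e=n_e/v$, where
$$
n_e=d_e(1+\delta_e+2\delta_{e'}-\bar\delta_e)-(\delta_{13}-\delta_{23})(\delta_{14}-\delta_{24})/d_e.
$$
The difference $n_e-(1+\frac12\delta_e+2\delta_{e'}-\bar\delta_e)$ lies between $-0.64\Sigma^2$ and $0.26\Sigma^2$. So for $u=n_e/v-1$, we have $-0.89\Sigma^2\leq u-\frac34\ell_e\leq1.19\Sigma^2$ and $|u|\leq2.34\Sigma$. Taylor's formula gives $0\leq\varphi_e-\varphi_0+\frac{2\sqrt2}9u\leq0.038u^2$, and \eqref{angles} follows.

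Next consider the tetrahedra with deficits $t\delta_e$ for $0\leq t\leq1$. They also satisfy \eqref{angles}. Let $\eta_e(t)=1-\sqrt{1-t\delta_e}$. The Schl\"afli formula $\sum d_e\dot\varphi_e=0$ and integration by parts yield
$$
\sum_e\varphi_e-6\varphi_0=\sum_e\int_0^1\dot\eta_e(t)\bigl(\varphi_e(1)-\varphi_e(t)\bigr)dt.
$$
Here $\dot\eta_e\leq0.52\delta_e$, and $\int_0^1(1-t)\dot\eta_e\,dt$ lies between $0.25\delta_e$ and $0.254\delta_e$. Using \eqref{angles}, we obtain
\begin{equation}\label{anglesum}
\sum_e\varphi_e-6\varphi_0\geq\tfrac{\sqrt2}6\bigl(0.5A-0.254(Q+6O)\bigr)-0.0207\Sigma^2\geq-0.0806Q+0.0764A-0.401O.
\end{equation}

Finally, $\chi'(d)=(8.5\alpha-4.75\sin2\alpha)\tan\alpha$. We have $\chi(1)=-0.0003\ldots$, $\chi'(1)<0.19455$, and $\chi''>1.24$ for $0.927\leq d^2\leq1$. Hence $\chi(d_e)-\chi(1)\geq-0.09728\delta_e+0.13\delta_e^2$, and \eqref{angles} gives
$$
\sum_e\varphi_e\bigl(\chi(d_e)-\chi(1)\bigr)\geq-0.11975\Sigma+0.16Q-0.046A-0.0035\Sigma^2.
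$$
Adding \eqref{anglesum} with the weight $\frac{32}3+\chi(1)$, and using \eqref{v} for $57V(P)$, we get \eqref{M}.
\end{proof}

\section{The parts above the faces}
\label{secfaces}

\begin{prop}\label{faces}
We have $\mathcal F\leq1.25\Sigma+4.92Q+6.83A+1.33O$.
\end{prop}

The idea is the following. The edge $[p_1,p_3]$ is too short by about $\delta_{13}/2$. So $\partial K$ may fall short of $\partial B(p_1,1)$ near $p_3$, and of $\partial B(p_3,1)$ near $p_1$. However, \eqref{kernel} forces the two places to share a single deficit.

A \emph{flag} is an ordering of the four vertices. We describe everything for the flag $(1,2,3,4)$. Quantities belonging to its \emph{neighbor} $(1,2,4,3)$ get a star, and those belonging to its \emph{partner} $(3,4,1,2)$ get a prime.

The ray from $p_1$ through $o$ divides the cone of $P$ at $p_1$ into three cones. One of them consists of the vectors
$$
n=t_3(p_3-p_1)+t_4(p_4-p_1)-\tfrac43t_0p_1,\qquad t=(t_3,t_4,t_0)\in[0,\infty)^3.
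$$
We set
\begin{gather*}
\Lambda=t_3+t_4+\tfrac43t_0,\qquad\ell=\delta_{13}t_3+\delta_{14}t_4,\qquad
F=t_3^2+t_3t_4+t_4^2+\tfrac43t_0(t_3+t_4)+\tfrac23t_0^2,\\
F_1=F+0.073t_3t_4,\qquad\mathcal B=2\bigl(\Lambda-\sqrt{F_1}\bigr)\geq0,\qquad\omega=\mathcal B/\sqrt{F_1}.
\end{gather*}
Then
\begin{equation}\label{norm}
|n|^2=F-\Lambda\ell+\delta_{34}t_3t_4-\tfrac{16}9\bigl(\tfrac38-R^2\bigr)t_0^2.
\end{equation}

We regard each $\psi_j$ as a linear function on $\R^4$, non-negative on $\mathcal C$. We also define the linear functions
$$
q_j=\delta_{1j}\psi_1-\psi_j\quad(j=2,3,4),\qquad\sigma=-\tfrac13(\kappa_2q_2+\kappa_3q_3+\kappa_4q_4).
$$
If $y\in K$ and $w=|y-p_1|^2$, then at $\Phi(y)$ we have $\psi_1=1-w$, and $\sigma=\frac43(\psi(y)+kw)$ by \eqref{sumpsi}. So on $\mathcal C$, by \eqref{basic},
\begin{equation}\label{trivial}
\sigma\geq0,\qquad q_j\leq\delta_{1j}\psi_1,\qquad q_4^-\leq\lambda\bigl(3\sigma+(\delta_{12}+\delta_{13})\psi_1\bigr),\qquad\mbox{where }\lambda=\frac1{1-s_4}.
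\end{equation}

Our first lemma converts linear inequalities on $\mathcal C$ into bounds for $\mathcal D=\frac2{17}|n|\bigl(\frac{16}3-f\bigr)$ along the ray in the direction $n$.

\begin{lemma}\label{pointwise}
We have $\mathcal D\leq\ell\max\{1,\frac2{17\omega}\}$. In addition, $\mathcal D\leq\ell-\Gamma$ holds whenever $\Gamma\in\R$ and $0\leq N\leq t_0$ satisfy
\begin{equation}\label{hyp}
t_3q_3+t_4q_4\leq(\ell-\Gamma)\psi_1+N\sigma\quad\mbox{on }\mathcal C,
\end{equation}
and $\Gamma$ is at most the value of $\mathcal B-\frac2{17}\sqrt{F_1}$ at $(t_3,t_4,t_0-N)$.
\end{lemma}

\begin{proof}
Let $y$ be opposite to the point where the ray leaves $K$, and let $w=|y-p_1|^2\leq1$ and $D=\frac1r-r$. We have $\cos\omega_0=(1+r^2-w)/(2r)$, so $r^2/\cos\omega_0-r^2\leq\frac w{2-w}$. Also $\frac{19}3r^3-r^2\geq\frac{16}3-\frac{17}2D$. Therefore
\begin{equation}\label{Dfirst}
\mathcal D\leq|n|D+\tfrac2{17}\sqrt{F_1}\,\frac w{2-w}.
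\end{equation}
Expanding $\bigl|p_1+rn/|n|-y\bigr|^2=1$ gives
$$
|n|D=t_3q_3+t_4q_4-t_0\sigma-\bigl(\Lambda-\ell-\tfrac43kt_0-|n|/r\bigr)w.
$$
By \eqref{hyp} and $\sigma\geq\frac43kw$, the number $y_0=\ell-\Gamma-|n|D$ satisfies
\begin{equation}\label{y0}
y_0\geq\bigl(\Lambda-\Gamma-\tfrac43kN-|n|/r\bigr)w.
\end{equation}
Now \eqref{hyp} always holds with $\Gamma=N=0$, and $r\geq|n|/\Lambda$ because $p_1+n/\Lambda\in P$. Hence $|n|D\leq\ell$, and \eqref{norm} yields
$$
\frac{|n|}r=\frac{|n|D}2+\sqrt{|n|^2+\frac{|n|^2D^2}4}\leq\frac{|n|D}2+\sqrt{F_1}-\frac\ell2.
$$
Substituting this into \eqref{y0}, we get $y_0\geq(\mathcal B-\Gamma-\frac83kN)\frac w{2-w}$. So \eqref{Dfirst} becomes
$$
\mathcal D\leq\ell-\Gamma+\Bigl(\tfrac2{17}\sqrt{F_1}-\mathcal B+\Gamma+\tfrac83kN\Bigr)\frac w{2-w}.
$$
For $\Gamma=N=0$, we have $\frac w{2-w}\leq\ell/\mathcal B$, and the first claim follows. As $\partial\sqrt{F_1}/\partial t_0\leq\sqrt{2/3}$, the $t_0$-derivative of $\mathcal B-\frac2{17}\sqrt{F_1}$ exceeds $0.9>\frac83k$. This proves the second claim.
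\end{proof}

Next we produce the linear inequalities. Let
$$
\tau=2.9(\delta_{13}+\delta_{14}),\qquad\bar b=2.9(\delta_{13}+\delta_{23})+0.75\Sigma^2,\qquad b=\lambda\bar b.
$$
Since $\delta_{13}+\delta_{23}\leq\Sigma-s_4$, we have $\lambda^4b\leq0.216$. We define
$$
L=\sup\bigl\{q_3-bq_4^-\colon\mbox{points of $\mathcal C$ with }\psi_1=1\mbox{ and }-\kappa_2q_2\leq\tau\bigr\}.
$$
All $q_j$ vanish at $\Phi(p_1)$, so $0\leq L\leq\delta_{13}$.

\begin{lemma}\label{sharing}
\begin{description}
\item[(i)] We have $L+L'\leq\delta_{13}+(\Delta^2)_{13}+0.212\bigl((\Delta^2)_{14}+(\Delta^2)_{23}\bigr)+0.0621s_1s_3$.
\item[(ii)] There exist $\zeta\in[0,0.345]$ and $\varepsilon\in[0,L]$ such that, with $g=3\zeta/(1-\kappa_3\zeta)$,
$$
q_3\leq\varepsilon\psi_1+bq_4^-+g\sigma\mbox{ \ on $\mathcal C$},\qquad L-\varepsilon=\zeta(\tau-\kappa_3\varepsilon-\kappa_4\delta_{14}).
$$
\end{description}
\end{lemma}

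\begin{proof}
If $\delta_{13}=0$, then $L=L'=0$, and we take $\zeta=\varepsilon=0$. So let $\delta_{13}>0$.

For (i), take competitors for $L$ and $L'$ at which the maximized functions are non-negative. Write $q=(0,q_2,q_3,q_4)$ and $q'=(q_1',q_2',0,q_4')$. The vectors $(\psi_j)$ of these two points are $He_1-q$ and $He_3-q'$, where $e_j$ is the standard basis. Hence \eqref{kernel} says that
$$
q_3+q_1'\leq\delta_{13}+\langle q,H^{-1}q'\rangle,\qquad\mbox{where }H^{-1}={\rm Id}-\Delta+\Delta^2H^{-1}.
$$
Put $x=q_4^-$, $x'=(q_2')^-$, $u=q_2^-$ and $u'=(q_4')^-$. Then $x\leq\delta_{13}/b\leq0.345$, and
$$
u\leq\frac\tau{1-s_2}\leq\min\{b'-0.75\Sigma^2,\ 0.212,\ 3.129s_1\}.
$$
Hence $|q|\leq\min\{0.421,\,x+3.285s_1\}$. The analogous bounds hold for $q'$. Since $q^+\leq\Delta e_1$ and $(q')^+\leq\Delta e_3$ coordinatewise, we have
\begin{align*}
\langle q,q'\rangle&\leq ux'+u'x+(\Delta^2)_{13},\\
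-\langle q,\Delta q'\rangle&\leq\tfrac14\Sigma^2(x+x')+(\Delta^2)_{14}u'+(\Delta^2)_{23}u,\\
\langle q,\Delta^2H^{-1}q'\rangle&\leq1.079\Sigma^2\bigl(0.421(x+x')+10.8s_1s_3\bigr).
\end{align*}
In the sum, the coefficient of $x$ is at most $b$, and that of $x'$ is at most $b'$. This proves (i).

For (ii), the constraint in the definition of $L$ is strict at $\Phi(p_1)$. So there is a Lagrange multiplier $\zeta\geq0$ such that
$$
q_3-bq_4^-\leq L\psi_1+\zeta(3\sigma+\kappa_3q_3+\kappa_4q_4-\tau\psi_1)\quad\mbox{on }\mathcal C.
$$
Evaluating at $\Phi(p_1)$ gives $\zeta\tau\leq L$, and hence $\zeta\leq0.345$. We insert $q_4\leq\delta_{14}\psi_1-q_4^-$, divide by $1-\kappa_3\zeta$, and use $b\kappa_3\leq\kappa_4$. This gives (ii) with $\varepsilon=(L-\zeta\tau+\zeta\kappa_4\delta_{14})/(1-\kappa_3\zeta)$.
\end{proof}

We integrate in the chart $t=(1,a,c)$, where $a,c\geq0$. Elementary integration gives
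\begin{gather*}
m_0=\iint F^{-2}\,da\,dc=\frac9{\sqrt2}\arctan\frac1{\sqrt2}-\frac{2\pi}{\sqrt3}=0.289290\ldots,\\
\int_{c=0}F^{-2}da=0.472799\ldots,\qquad\int_{c=0}aF^{-2}da=0.263600\ldots,\qquad\int_{a=0}F^{-2}dc=0.458444\ldots
\end{gather*}
Let $\PP$ and $\E$ refer to the probability density $F^{-2}/m_0$. Integrating by parts the products of $1$, $a$ and $c$ with the partial derivatives of $F^{-2}$ gives linear equations for the moments of $F^{-3}$. Solving them yields
\begin{equation}\label{moments}
\E(\Lambda/F)<0.6592,\qquad\E(a\Lambda/F)<0.3669,\qquad\E(c^2/F)<0.161.
\end{equation}
For $0\leq\alpha\leq1$, we put $z_\alpha=\lambda(\alpha bt_3-t_4)^+$ and $z_\alpha^*=\lambda^*(\alpha b^*t_4-t_3)^+$.

\begin{lemma}\label{probabilities}
\begin{description}
\item[(i)] $\int_0^1\PP(t_0<\alpha gt_3)\,d\alpha\leq2.452\zeta$ and $\int_0^1\PP(t_0<\alpha g^*t_4)\,d\alpha\leq1.39\zeta^*$.
\item[(ii)] $\E z_1\leq0.1545\bar b$, $\int_0^1\PP(t_0<3z_\alpha)\,d\alpha\leq0.263\bar b$ and $\int_0^1\PP(t_0<3z_\alpha^*)\,d\alpha\leq0.019\bar b^*$.
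\item[(iii)] $\E\bigl(\frac2{17\omega}-1\bigr)^+\leq0.0212$, and $\int_0^1\PP\bigl(\omega<\frac2{17}+\alpha x\bigr)d\alpha\leq0.0232+0.28x$ for $0\leq x\leq0.073$.
\end{description}
\end{lemma}

\begin{proof}
Interchanging $t_3$ and $t_4$ in an event amounts to multiplying the density by $a$.

For (i), we use $F\geq j^2+ja+a^2$ with $j=1+\frac23c$. It gives $\int F^{-2}da\leq0.4728j^{-3}$ and $\int aF^{-2}da\leq0.26361j^{-2}$. So the two integrals are at most $0.8172g/(1+\frac23g)$ and $0.4557g^*/(1+\frac13g^*)$. Now (i) follows from $\kappa_j\leq1.036$.

For (ii), we use $F\geq j^2+\frac43jc+\frac23c^2$ with $j=1+\frac a2$. It gives $\E z_1\leq\lambda bf_1(b)$, where $f_1(b)=0.7924b/(1+\frac b2)$. Next, on the triangle with vertices $(0,0)$, $(a_0,0)$ and $(0,c_0)$, we have
\begin{equation}\label{triangle}
\iint(1+\xi a+\eta c)^{-3}=\frac{a_0c_0}{2(1+\xi a_0)(1+\eta c_0)}\qquad\mbox{for }\xi,\eta\geq0,
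\end{equation}
and $\iint a(1+\xi a+\eta c)^{-4}$ is at most $a_0/3$ times this. As $\sqrt F\geq1+\frac a2+\frac23c$, the second quantity in (ii) is at most $\lambda bf_2(b)$, where
$$
f_2(b)=\frac{3b}{2m_0}\int_0^1\frac{\alpha^2\,d\alpha}{(1+\alpha b/2)(1+2\alpha b)}.
$$
The third is at most $0.072\lambda^*b^*f_2(b^*)$. Both $f_i(b)/\sqrt b$ increase on $(0,0.216]$, so $\lambda bf_i(b)\leq\bar bf_i(\lambda^4b)\leq\bar bf_i(0.216)$. This proves (ii).

For (iii), let $0<\theta\leq0.191$. The set $\{\omega\geq\theta\}$ is a convex cone, symmetric in $t_3$ and $t_4$. It contains $(0,0,1)$, $(1,a_0,0)$ and $(1,0,c_0)$, where $a_0<0.308$ and $c_0$ are given by
$$
a_0+\frac1{a_0}=\frac{0.927}{\theta+\theta^2/4}-1.073,\qquad\frac{c_0}{1+\frac89c_0}=\frac{3\theta}4.
$$
So its complement is covered by the triangle above and its mirror image. By the inequality of arithmetic and geometric means, $(1+a)F^{-2}\leq(1+\frac a3+\frac89c)^{-3}$. Therefore \eqref{triangle} gives
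$$
\PP(\omega<\theta)\leq p(\theta)=\frac{1.297\theta^2}{0.927-1.28\theta}.
$$
The expectation in (iii) is at most $\frac2{17}\int_0^{2/17}p(\theta)\theta^{-2}d\theta<0.0212$. The function $\int_0^1p(\frac2{17}+\alpha x)\,d\alpha$ is convex in $x$. It is below $0.0232$ at $x=0$, and below $0.0436$ at $x=0.073$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{faces}]
\emph{Step 1: a pointwise bound.} Let $\gamma=\delta_{13}-\varepsilon$ and $\gamma^*=\delta_{14}-\varepsilon^*$. For $0\leq\alpha\leq1$, Lemma~\ref{sharing} (ii) and \eqref{trivial} give
$$
q_3^+\leq(\delta_{13}-\alpha\gamma)\psi_1+\alpha bq_4^-+\alpha g\sigma,
$$
and similarly for $q_4^+$. Using the last inequality of \eqref{trivial} and its starred version, we see that \eqref{hyp} holds with
\begin{align*}
\Gamma&=\alpha(\gamma t_3+\gamma^*t_4)-(\delta_{12}+\delta_{13})z_\alpha-(\delta_{12}+\delta_{14})z_\alpha^*,\\
N&=\alpha(gt_3+g^*t_4)+3z_\alpha+3z_\alpha^*.
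\end{align*}
Call $\alpha$ \emph{admissible} at $t$ if $N\leq t_0$ and $\omega(t_3,t_4,t_0-N)\geq\frac2{17}+\alpha(\delta_{13}+\delta_{14})$. Since $\sqrt{F_1}\geq\max\{t_3,t_4\}$, Lemma~\ref{pointwise} applies to every admissible $\alpha$.

Let $\nu(t)$ be the measure of the set of those $\alpha\in[0,1]$ that are not admissible. We use the largest admissible $\alpha$, which is at least $1-\nu$. If there is none, we use the first claim of Lemma~\ref{pointwise}. In both cases, $\mathcal D\leq t_3\mathcal Y+t_4\mathcal Y^*$, where
$$
\mathcal Y=\varepsilon+\gamma\nu+\delta_{13}\Bigl(\frac2{17\omega}-1\Bigr)^++(\delta_{12}+\delta_{13})\frac{z_1}{t_3}.
$$

The density decreases in $c$, so $\PP(c<f_1(a)+f_2(a))\leq\PP(c<f_1(a))+\PP(c<f_2(a))$ for any $f_1,f_2\geq0$. The event $\{\omega<\theta\}$ is also of the form $\{c<f(a)\}$. Hence Lemma~\ref{probabilities} yields
\begin{gather*}
\E\nu\leq2.452\zeta+1.39\zeta^*+\eta,\\
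\eta=0.0232+1.043\delta_{13}+0.763(\delta_{14}+\delta_{23})+0.056\delta_{24}+0.016\Sigma<0.101.
\end{gather*}

\emph{Step 2: the weight.} In our chart, $d\Omega=\frac{\sqrt2}6v\kappa_2|n|^{-3}da\,dc$. Therefore
\begin{equation}\label{flagsum}
\mathcal F\leq\frac{17\sqrt2}{12}m_0\sum_{\rm flags}\E(\rho\mathcal Y)\leq0.57959\sum_{\rm flags}\E(\rho\mathcal Y),\qquad\rho=\frac{v\kappa_2F^2}{|n|^4}.
\end{equation}
We have $v\kappa_2\leq\sqrt{4k}\leq1+0.259\Sigma$. By \eqref{norm} and \eqref{basic}, $|n|^2\geq(1-u)F$, where
$$
u=\frac{\Lambda\ell+0.116\Sigma c^2}F\leq\bar u=\max\{\delta_{13}+\delta_{14},\,0.174\Sigma\}.
$$
It follows that $\rho\leq1+0.259\Sigma+2.286u$. Thus $\rho\leq\overline M$, and $\E\rho\leq M$ by \eqref{moments}, where
\begin{align*}
\overline M&=1+0.259\Sigma+2.286\bar u<1.186,\\
M&=1+0.302\Sigma+1.507\delta_{13}+0.839(\delta_{14}+\delta_{23})<1.133.
\end{align*}
Neighbors have the same $\overline M$, and partners have the same $M$ and $\eta$.

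We use $M$ for the constant term $\varepsilon$ of $\mathcal Y$, and $\overline M$ for the other terms. In \eqref{flagsum}, we bound $\gamma\zeta^*$ by $\delta_{13}\zeta^*$, and exchange this term with the term $\delta_{14}\zeta$ of the neighbor. After that, our flag contributes at most
\begin{equation}\label{oneflag}
M\varepsilon+\overline M\eta\gamma+\overline M\zeta(2.452\gamma+1.39\delta_{14})+\overline M\bigl(0.0212\delta_{13}+0.1545(\delta_{12}+\delta_{13})\bar b\bigr).
\end{equation}

\emph{Step 3: eliminating $\zeta$.} We claim that the first three terms of \eqref{oneflag} add up to at most $ML+\overline M\eta(\delta_{13}-L)$. By the formula for $L-\varepsilon$, it suffices to show that
$$
\overline M\bigl(2.452(\delta_{13}-\varepsilon)+1.39\delta_{14}\bigr)\leq(M-\overline M\eta)(\tau-1.036\varepsilon-1.036\delta_{14}).
$$
The worst case is $\varepsilon=0$, and we may assume that $\tau>0$. Let $x=\delta_{14}/(\delta_{13}+\delta_{14})$. The definitions give $\overline M/M\leq\varrho=1.05+0.05x$. So the claim follows from
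$$
\varrho(2.452-1.062x)\leq(1-0.101\varrho)(2.9-1.036x)\qquad\mbox{for }0\leq x\leq1.
$$

\emph{Step 4: summation.} We replace $\overline M$ by $1.186$. As $M>1.186\eta$, Lemma~\ref{sharing} (i) shows that a flag and its partner together contribute at most
\begin{gather*}
M\delta_{13}+1.133\Bigl((\Delta^2)_{13}+0.212\bigl((\Delta^2)_{14}+(\Delta^2)_{23}\bigr)+0.0621s_1s_3\Bigr)\\
+1.186\Bigl((\eta+0.0424)\delta_{13}+0.1545\bigl((\delta_{12}+\delta_{13})\bar b+(\delta_{34}+\delta_{13})\bar b'\bigr)\Bigr).
\end{gather*}
Taking half the sum over the twelve pairs of partners acts as follows:
\begin{gather*}
\delta_{13}\mapsto\Sigma,\qquad\delta_{12}+\delta_{34}\mapsto2\Sigma,\qquad\delta_{13}^2\mapsto Q,\qquad\delta_{13}(\delta_{14}+\delta_{23})\mapsto A,\\
\delta_{13}\delta_{24}\mapsto2O,\qquad(\Delta^2)_{13}\mapsto A,\qquad(\Delta^2)_{14}+(\Delta^2)_{23}\mapsto2A,\qquad s_1s_3\mapsto Q+3A+4O,\\
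(\delta_{12}+\delta_{13})(\delta_{13}+\delta_{23})+(\delta_{34}+\delta_{13})(\delta_{13}+\delta_{14})\mapsto2Q+3A.
\end{gather*}
Therefore
\begin{align*}
\frac{\mathcal F}{1.15918}\leq{}&\Sigma+0.302\Sigma^2+1.507Q+0.839A+1.133(0.063Q+1.611A+0.249O)\\
&+1.186\bigl(0.0656\Sigma+0.05\Sigma^2+1.941Q+2.11A+0.112O\bigr).
\end{align*}
Substituting $\Sigma^2=Q+2A+2O$ completes the proof.
\end{proof}

\section{The parts along the edges}
\label{secedges}

\begin{prop}\label{edges}
Let $\mathcal R=0.29A+0.01\Sigma^2$.
\begin{description}
\item[(i)] We have $\sum_eG_e\geq0.026\Sigma-\mathcal R$.
\item[(ii)] If $\Sigma\leq0.008$, then $\sum_eG_e\geq3G_0-0.26\Sigma-\mathcal R$.
\item[(iii)] Suppose that $\Sigma=0$ and $\sum_eG_e=3G_0$. Then for each pair of opposite edges, $K$ agrees with the spindle in one of the two wedges, and with the Reuleaux tetrahedron in the other.
\end{description}
\end{prop}

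We describe everything for $e=[p_3,p_4]$, and drop the index $e$ when possible. Let $\xi$ be the coordinate along $e$, equal to $d/2$ at $p_3$ and $-d/2$ at $p_4$. Let $\varrho$ be the distance from the line of $e$. The bisector plane cuts $W$ into two halves. In the half bounded by the plane of $p_1,p_3,p_4$, let $\vartheta\in[0,\varphi/2]$ be the angle from this plane. The other half is treated in the same way, with $p_2$ in place of $p_1$.

With $h=\sqrt{1-d^2/4}$, the spindle is $\xi^2+\varrho^2+2h\varrho\leq d^2/4$. Let $E_e$ be the part of $K\cap W$ outside the spindle, and let $U_e=V(E_e)$.

The circumradius $R_1$ of the triangle $[p_1,p_3,p_4]$ satisfies $\frac13-\frac19(\delta_{13}+\delta_{14}+\delta_{34})\leq R_1^2\leq\frac13$. In our coordinates,
\begin{equation}\label{psiwedge}
\psi=\frac{d^2}4-\xi^2-\varrho^2-2\varrho\,m(\vartheta),\qquad m(\vartheta)=\sqrt{R_1^2-d^2/4}\,\cos\vartheta+\sqrt{R^2-R_1^2}\,\sin\vartheta.
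\end{equation}
We have $m>0.27$ on both planes bounding $W$, and hence on all of $W$.

By the \emph{model} we mean the Reuleaux tetrahedron, described in the same coordinates. Its quantities get the index $0$. Thus $E_0$ is the part of $\{\xi^2+\varrho^2+\sqrt3\varrho\cos\vartheta\leq\frac14,\ \vartheta\leq\varphi_0/2\}$ outside the spindle, in both halves, and $V(E_0)<0.00077$.

Let $a=2\xi/d$, $z=2\varrho/d$, $N=1+z^2$ and $\nu=\frac1{12}+\frac58z^2$. We define
$$
w_\pm=\frac1{d^2}\left(\frac{2\pm a}N\mp\nu a\bigl(z^2+(1\pm a)^2\bigr)\right),\qquad
Z(x)=2w_+(x-p_3)+2w_-(x-p_4).
$$
The vector field $Z$ is smooth, and tangent to every plane through $e$. Below, surface integrals are over $W\cap\partial K$ unless stated otherwise, $u$ is the exterior unit normal, and $y=x-u$. We set
$$
\varpi=19-\dv Z,\qquad J_e=\int\bigl(\langle Z,u\rangle-1\bigr)dS,\qquad I_j=\int\psi_j(y)\,dS\geq0.
$$

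\begin{lemma}\label{field}
We have $G_e=J_e+\int_{E_e}\varpi$ and $J_e\geq I_3+I_4$. In addition, $d^2\dv Z\leq18.39$ on $E_e$, and $\dv Z_0\geq17.43$ on $E_0$.
\end{lemma}

\begin{proof}
Direct calculation gives $w_+|x-p_3|^2+w_-|x-p_4|^2=1$. Since
\begin{equation}\label{psiy}
\psi_j(x-u)=2\langle x-p_j,u\rangle-|x-p_j|^2,
\end{equation}
we get $\langle Z,u\rangle-1=w_+\psi_3(y)+w_-\psi_4(y)$. This vanishes on the spindle. So the divergence theorem gives
\begin{equation}\label{area}
S(W\cap\partial K)=\varphi S_d+\int_{E_e}\dv Z-J_e,
\end{equation}
which is the formula for $G_e$.

On $K\cap W$, \eqref{psiwedge} gives $a^2+z^2+1.08z\leq1$. Hence $z\leq0.6$, $z^2\leq1-|a|$ and $\nu N(N+a^2)\leq1$. For $a\geq0$, these imply $w_+\geq w_-\geq(2-a)/N\geq1$, and the case $a\leq0$ is symmetric. Thus $J_e\geq I_3+I_4$.

Next,
\begin{equation}\label{div}
d^2\dv Z=\frac4N+\frac{16}{N^2}+4\nu N-a^2\Bigl(\frac73+\frac{55}2z^2\Bigr).
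\end{equation}
This decreases in $a^2$, and also in $z$ for $z\leq0.6$. On the curve $a^2+z^2+cz=1$, for $z\leq0.318$, it lies between $\Pi+75z^4$ and $\Pi+82z^4$, where
$$
\Pi=18+\tfrac73cz-\tfrac{175}3z^2+\tfrac{55}2cz^3.
$$
The set $E_e$ is outside the curve with $c=3.642$, on which $z\leq0.2566$ and $\Pi+82z^4<18.39$. The set $E_0$ is inside the curve with $c=2\sqrt2$, on which $z\leq0.318$ and $\Pi+75z^4>17.43$.
\end{proof}

\begin{lemma}\label{sizes}
Let $\mu=0.112$ if $\Sigma\leq0.008$, and $\mu=0.141$ otherwise. Then
$$
U_e\leq0.00091+0.025\bar\delta_e,\qquad0.055-13.9U_e\leq I_j\leq\mu\quad\mbox{for }j=1,2.
$$
\end{lemma}

\begin{proof}
Let $h_1$ be the distance of $p_1$ from the line of $e$, let $\xi_1$ be its $\xi$-coordinate, and let $l_1^2=1-h_1^2$. The ball $B(p_1,1)$ is $(\xi-\xi_1)^2+\varrho^2+2h_1\varrho\cos\vartheta\leq l_1^2$, and
$$
0\leq l_1^2-d^2/4=\tfrac12(\delta_{13}+\delta_{14})+\xi_1^2\leq0.52(\delta_{13}+\delta_{14}).
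$$
Rescale $\xi-\xi_1$ by $l_1$, and $\varrho$ by $l_1^2/(h_1\cos\vartheta)$. This shows that the volume of the ball per unit angle is $l_1^5(h_1\cos\vartheta)^{-2}$ times a decreasing function of $l_1/(h_1\cos\vartheta)$.

Compare with the unit ball $B_*=\{\xi^2+\varrho^2+2h\varrho\cos\vartheta\leq d^2/4\}$. The volume of $B_*$ per unit angle is at most $V_d/\cos^2\vartheta$, and that of $B(p_1,1)$ is larger by a factor of at most
\begin{equation}\label{factor}
\Lambda_1=(2l_1/d)^5(h/h_1)^2\leq1+6.85(\delta_{13}+\delta_{14})/d^2.
\end{equation}
Hence $U_e\leq V_d\bigl((\Lambda_1+\Lambda_2)\tan\frac\varphi2-\varphi\bigr)$. Now $V_d\leq0.004884d^5$ and \eqref{angles} give the bound for $U_e$, as well as $\varphi\leq1.251$.

Let $\mathsf h$ be the altitude of $P$ at $p_1$, and let $\mathsf a$ be the area of the section of $K\cap W$ by the plane of $p_2,p_3,p_4$. By \eqref{psiy} and the divergence theorem,
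$$
I_1+\int|x-p_1|^2dS=6V(K\cap W)+2\mathsf h\mathsf a.
$$
Here $0.8\leq v\sqrt{2/3}\leq\mathsf h\leq\sqrt{2/3+\Sigma/9}$. The area $\mathsf a$ lies between the areas of the segments of a unit disk with half-chords $d/2$ and $l_2$.

For the upper bound, we use $|x-p_1|^2\geq h_1^2\geq h_1^2\psi_1(y)$. In general and for $\Sigma\leq0.008$, respectively, we get
$$
I_1\leq\frac{6\cdot0.00885+2\cdot0.822\cdot0.1137}{1.712},\qquad
I_1\leq\frac{6\cdot0.00714+2\cdot0.818\cdot0.0931}{1.745}.
$$
For the lower bound, we use $|x-p_1|\leq1$, \eqref{area} and $\dv Z\leq19.84$. With $d=2\sin\alpha$, they give
$$
I_1\geq1.6(\alpha-\sin\alpha\cos\alpha)-1.251(S_d-6V_d)-13.9U_e\geq0.055-13.9U_e.
$$
The bounds for $I_2$ are symmetric.
\end{proof}

Opposite wedges interact through \eqref{kernel}. Let $I_j'$ belong to $e'=[p_1,p_2]$, and let $\Psi_e=\int\psi(y)\,dS$.

\begin{lemma}\label{opposite}
If $J_e,J_{e'}\leq\mu$, then
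$$
J_e+J_{e'}\geq\frac1{1.006\mu}\Bigl(\frac{\Psi_e\Psi_{e'}}k+\sum_{i\leq2<j}\delta_{ij}I_iI_j'\Bigr)-\mathcal R_e,
$$
where $\mathcal R_e=0.141\bigl((\delta_e+\delta_{e'})\bar\delta_e+2.1\Sigma^4\bigr)$. The sum of $\mathcal R_e$ over the three opposite pairs is at most $\mathcal R$.
\end{lemma}

\begin{proof}
Integrating \eqref{kernel} over the two wedges gives $\langle I,H^{-1}I'\rangle\geq\Psi_e\Psi_{e'}/k$. Entrywise, $H^{-1}\leq{\rm Id}-\Delta+\Delta_2$, where $\Delta_2=\Delta^2+\Delta^4+\cdots$ has row sums below $0.006$.

All coordinates of $I$ and $I'$ lie in $[0,\mu]$. In $\langle I,({\rm Id}+\Delta_2)I'\rangle$, the terms containing $I_3$, $I_4$, $I_1'$ or $I_2'$ add up to at most $1.006\mu(J_e+J_{e'})$. The other terms add up to at most $\mu^2\bigl((\delta_e+\delta_{e'})\bar\delta_e+2.1\Sigma^4\bigr)$. Finally, the three numbers $(\delta_e+\delta_{e'})\bar\delta_e$ add up to $2A$.
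\end{proof}

\begin{proof}[Proof of Proposition~\ref{edges}]
The two lower bounds for $J_e+J_{e'}$ derived below are less than $\mu$. So in proving them, we may assume that $J_e,J_{e'}\leq\mu$.

For (i), Lemmas~\ref{sizes} and~\ref{opposite} give
$$
J_e+J_{e'}\geq\bar\delta_e\bigl(0.0213-5.39(U_e+U_{e'})\bigr)-\mathcal R_e.
$$
By Lemma~\ref{field}, $\varpi\geq0.61-19.84\delta_e$ on $E_e$. Using $\bar\delta_e\leq0.073-\delta_e$, we get
$$
5.39\bar\delta_eU_e-\int_{E_e}\varpi\leq(14.45\delta_e-0.2165)^+(0.002735-0.025\delta_e)\leq0.016\delta_e.
$$
Summing gives $\sum G_e\geq0.0426\Sigma-0.016\Sigma-\mathcal R$, and (i) follows.

\medskip
For (ii), let $\Sigma\leq0.008$. Then $k\leq0.2511$, and $\dv Z\leq18.54$ and $\varpi>0$ on $E_e$. By \eqref{psiwedge} and \eqref{basic}, the function $m$ differs from the model function $m_0$ by
\begin{equation}\label{mchange}
-0.26\Sigma\leq m(\vartheta)-m_0(\vartheta)\leq0.52\Sigma.
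\end{equation}
Let $\omega=1/(\beta+|x|^2)=1/(1-\psi(x))$ and $Y=2\omega x$. On $E_e$ and on the boundary of the spindle in $W$, we have $1\leq\omega\leq1.185$. Furthermore,
$$
\langle Y,u\rangle-1=\omega\psi(y),\qquad\dv Y=2\omega+4\beta\omega^2\geq4.5.
$$
Let $T$ be the integral of $\omega\psi(y)$ over the boundary of the spindle in $W$. The field $Y$ points into $W$ along both bounding planes. So the divergence theorem for $Y-Z$ and $J_e\geq0$ give
$$
1.185\Psi_e\geq T-\int_{E_e}(\dv Z-\dv Y).
$$
With $\mathsf g=(\dv Z-\dv Y)/7.3-\varpi$, this becomes
\begin{equation}\label{Psi}
\frac{1.185}{7.3}\Psi_e\geq\frac T{7.3}-\int_{E_e}\mathsf g-\int_{E_e}\varpi.
\end{equation}
In the model, $y$ is $p_1$ or $p_2$, so $\Psi$ and $J$ vanish. The set $E_0$ meets the bounding planes in null sets. Hence $\int_{E_0}\varpi_0=G_0$ and $T_0/7.3=G_0+\int_{E_0}\mathsf g_0$. Also $\mathsf g_0\geq0$ on $E_0$, because $\dv Z_0\geq17.43$ and $\dv Y_0\leq5.87$ there.

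We compare the right-hand side of \eqref{Psi} with the model in three steps.

\emph{The spindle.} On its boundary, $\psi(y)=d^2/2-1+2hm(\vartheta)$. By \eqref{mchange}, this is at least the model value minus $0.5\delta_e+0.451\Sigma$. We also have $\psi(x)=2\varrho(h-m)$, $\varrho=\sqrt{1-\xi^2}-h$ and $dS=\varrho(1-\xi^2)^{-1/2}d\xi\,d\vartheta$. So in the coordinates $(a,\vartheta)$, the measure $\omega\,dS$ is at least $1-1.9\delta_e-0.4\Sigma$ times the model measure. The model measure has mass below $0.136$, and $T_0\leq0.0107$. As $\varphi\geq\varphi_0-0.72\Sigma$, a missing range of angles costs at most $0.009\Sigma$. Altogether,
$$
T\geq T_0-0.09\delta_e-0.08\Sigma.
$$

\emph{The integrand.} We have $\mathsf g\leq1.47$ on $E_e$. On $E_e\cap E_0$, the monotonicity of \eqref{div} gives $\dv Z\leq\dv Z_0/d^2$. There we also have $\psi\geq\psi_0-0.42\Sigma$ by \eqref{mchange}, and so $\dv Y\geq\dv Y_0-4.7\Sigma$. Thus
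$$
\mathsf g\leq\mathsf g_0+21.1\delta_e+0.65\Sigma\quad\mbox{on }E_e\cap E_0.
$$

\emph{The domain.} Within the first half of $W$, the ball $B_*$ from the proof of Lemma~\ref{sizes} is contained both in $B(p_1,1)$ and in the model ball. So $E_e\setminus E_0$ is covered by three sets, whose volumes we add over the two halves:
\begin{itemize}
\item the set $B(p_i,1)\setminus B_*$, of volume at most $0.0212\bar\delta_e$, since now $6.85/d^2$ in \eqref{factor} can be replaced by $6.1$;
\item the part of $B_*$ outside the spindle with $\vartheta>\varphi_0/2$, of volume at most $0.0006\bar\delta_e+0.0001\Sigma$ by \eqref{angles};
\item the part of the model spindle outside the actual one, of volume at most $\varphi_0(V_1-V_d)\leq0.017\delta_e$.
\end{itemize}

Consequently, the right-hand side of \eqref{Psi} is at least $G_0-\int_{E_e}\varpi-\epsilon_e$, where
$$
\epsilon_e=\frac{0.09\delta_e+0.08\Sigma}{7.3}+0.00077(21.1\delta_e+0.65\Sigma)+1.47(0.022\bar\delta_e+0.017\delta_e+0.0001\Sigma).
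$$
As $\sum_e\bar\delta_e=4\Sigma$, we have $\sum_e\epsilon_e\leq0.26\Sigma$.

Let $n_e=\bigl(1-(\int_{E_e}\varpi+\epsilon_e)/G_0\bigr)^+\in[0,1]$. Then $\Psi_e\geq6.16G_0n_e$. Since $G_0>0.000766$, Lemma~\ref{opposite} yields
$$
J_e+J_{e'}\geq1.02G_0n_en_{e'}-\mathcal R_e.
$$
Adding $\int_{E_e}\varpi\geq G_0(1-n_e)-\epsilon_e$ and the same inequality for $e'$, we arrive at
\begin{equation}\label{pairfinal}
G_e+G_{e'}\geq G_0\bigl(1+(1-n_e)(1-n_{e'})+0.02n_en_{e'}\bigr)-\epsilon_e-\epsilon_{e'}-\mathcal R_e.
\end{equation}
This proves (ii).

\medskip
In (iii), all error terms vanish, and $E_e\subset E_0$. Equality in the sum of the three inequalities \eqref{pairfinal} forces $\{n_e,n_{e'}\}=\{0,1\}$ for each pair. As $\varpi_0>0$ on $E_0$, this means that $E_e$ is a null set for one edge of the pair, and fills $E_0$ for the other.
\end{proof}

\section{Proof of Theorem~\ref{main}}

We may assume that $D=1$. Suppose that $V(K)\leq V_M$. We show that $K$ is a Meissner body.

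By Proposition~\ref{small}, the circumradius of $K$ satisfies $R^2>0.3706$. So the results of Sections~\ref{sectetra}--\ref{secedges} apply, and $\Sigma<0.073$. Lemma~\ref{mainterm}, Proposition~\ref{faces} and $A\leq\Sigma^2/3$ give
$$
\mathcal M-\mathcal M_0-\mathcal F-\mathcal R\geq0.309\Sigma-3.75Q-7.69A-5.37O\geq0.309\Sigma-3.82\Sigma^2.
$$
We substitute this into \eqref{split}, and distinguish three cases.

\medskip
\noindent{\bf Case 1.} $0.008\leq\Sigma<0.073$.

Proposition~\ref{edges} (i) gives
$$
17\bigl(V(K)-V_M\bigr)\geq0.335\Sigma-3.82\Sigma^2-0.0023.
$$
The right-hand side is concave in $\Sigma$, and positive at both $0.008$ and $0.073$. This contradicts $V(K)\leq V_M$.

\medskip
\noindent{\bf Case 2.} $0<\Sigma<0.008$.

Proposition~\ref{edges} (ii) gives
$$
17\bigl(V(K)-V_M\bigr)\geq0.049\Sigma-3.82\Sigma^2>0,
$$
which is again a contradiction.

\medskip
\noindent{\bf Case 3.} $\Sigma=0$.

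Now $P$ is a regular tetrahedron of edge length $1$. Proposition~\ref{faces} gives $\mathcal F=0$, so $K$ agrees with the Reuleaux tetrahedron above the four faces. By \eqref{split} and Proposition~\ref{edges} (ii),
$$
0\geq17\bigl(V(K)-V_M\bigr)=\sum_eG_e-3G_0\geq0.
$$
According to Proposition~\ref{edges} (iii), exactly one edge in each opposite pair is rounded, and the other is left sharp. Therefore $K$ is a Meissner body. \hfill$\Box$

\end{document}
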